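\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\spec{\operatorname{Spec}}
\def\Hilb{\operatorname{Hilb}}
\def\Perf{\operatorname{Perf}}
\def\Sym{\operatorname{Sym}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Exp{\operatorname{Exp}}
\def\Nm{\operatorname{Nm}}
\def\ord{\operatorname{ord}}
\def\vv{{\underline{v}}}
\def\nuv{{\underline{\nu}}}
\def\t{{\underline{t}}}
\def\mm{{\underline{m}}}
\def\w{\widetilde}
\def\A{\mathbb A}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\LL{\mathbb L}
\def\PP{\mathbb P}
\def\ZZ{\mathbb Z}
\def\OO{\mathcal O}
\def\m{\mathfrak m}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{remark}{\smallskip\noindent{\bf Remark.}}{\smallskip\par}
\newenvironment{proof}{\noindent{\bf Proof.}}{ $\Box$\smallskip\par}

\title{Perfect ideals and Poincar\'e series for surface singularities in three-space}
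\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X=\{f_1\cdots f_r=0\}$ be an arbitrary surface germ in affine three-space. We attach to $X$ a multi-index Poincar\'e series, whose coefficients are the classes of the varieties of ideals of finite colength and finite projective dimension in its local ring. We prove that this series is the plethystic exponential of an explicit rational function, given by the divisorial valuations of an embedded resolution. Up to normalization, that function is the motivic Igusa zeta function of $X$. The result holds over any perfect field and extends G\"ottsche's formula to singular surfaces.

In the complex case, we show that the Euler characteristics of these varieties are generated by $\prod_{j\ge1}\Delta_X(t_1^j,\ldots,t_r^j)$, where $\Delta_X$ is the monodromy zeta function in several variables. The proof is direct. For plane curves, it explains why the Poincar\'e series and the Alexander polynomial agree. The corresponding formula for threefolds is false.
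\end{abstract}

\section*{Introduction}

The subject of this paper is the relation between the ring of functions on a hypersurface singularity and its monodromy. A finite set of valuations filters a local ring, and a Poincar\'e series in several variables records the dimensions of the pieces. For the branches of a complex plane curve, Campillo, Delgado and Gusein-Zade found that this series is the Alexander polynomial of the link, or the monodromy zeta function if there is one branch \cite{cdg}. Delgado, Galindo and N\'u\~nez \cite{dgn} showed that the same equality governs finite sets of plane divisorial valuations, and derived from it their product formula of A'Campo type.

These results raise two questions. The first is why the equality holds. The original proofs compute both sides from a resolution and compare the answers, and the lack of a direct argument is stressed in \cite{cdg2,stevens}. The more recent proof in \cite{am} matches a recursion for the series with the cabling construction of the link. The second question is what replaces the equality for surfaces. Here a relation is known in the quasihomogeneous case \cite{ebeling}, but it depends on the grading. We answer both questions.

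Our answer comes from Hilbert schemes of points. The Poincar\'e series of a curve counts principal ideals by Euler characteristic, and this is how it enters the work of Oblomkov and Shende \cite{os}. On a curve, an ideal of finite colength is principal exactly when it has finite projective dimension, and we keep the latter condition. On a smooth surface it always holds, and the ideals are counted by G\"ottsche's formula \cite{go}. For rational double points it describes the smooth locus of the Hilbert scheme \cite{zheng}; the Euler characteristics of the whole Hilbert schemes of these points are computed in \cite{gns,nak}.

\medskip

We work over a perfect field $K$. Let $f_1,\ldots,f_r$ be nonzero polynomials in two or three variables which vanish at the origin. Set $f=f_1\cdots f_r$ and $X=\{f=0\}$, and let $\OO$ be the complete local ring of $X$ at the origin. The $f_i$ need not be irreducible or coprime, and the singularity need not be isolated. Power series can be replaced by polynomials without changing any given term of the series below (see Section~\ref{perfect}). An ideal $I\subseteq\OO$ of finite colength is called perfect if it has finite projective dimension, and its value $\vv(I)$ is the vector with components $\dim_K\OO/(I+(f_i))$. The perfect ideals of value $\mm\in\ZZ^r_{\ge0}$ form a variety $H_\mm$, and we define
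$$
P_X(\t)=\sum_{\mm\in\ZZ^r_{\ge0}}[H_\mm]\,\t^\mm,\qquad \t^\mm=t_1^{m_1}\cdots t_r^{m_r}.
$$
The coefficients lie in the Grothendieck ring of varieties, with the class $\LL$ of the affine line inverted.

\smallskip

Section~\ref{monodromy} treats the complex case. Let $\Delta_X$ be the monodromy zeta function of $(f_1,\ldots,f_r)$. For surfaces, Theorem~\ref{euler} states that
$$
\sum_\mm\chi(H_\mm)\,\t^\mm=\prod_{j\ge1}\Delta_X(t_1^j,\ldots,t_r^j).
$$
For curves the same proof gives only the factor $j=1$, which is the theorem of \cite{cdg}. The reason is the same in both cases: on the Hilbert scheme of $X$, the local Lefschetz number of the monodromy is $1$ at the perfect ideals and $0$ at all the others. We also show that the formula does not extend to hypersurfaces of dimension three.

\smallskip

The main result, Theorem~\ref{main} in Section~\ref{series}, computes $P_X$ itself for every surface $X$ as above. It gives a formula in terms of the divisorial valuations of an embedded resolution, which can be summarized as
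$$
P_X(\t)=\Exp\Big(\frac{\LL^2}{\LL-1}\,Z_f(\LL^2t_1,\ldots,\LL^2t_r)\Big).
$$
Here $\Exp$ is the plethystic exponential and $Z_f$ is the motivic Igusa zeta function of Denef and Loeser \cite{dl}. Over a finite field we obtain the number of perfect ideals of each value (Corollary~\ref{finite}). Over $\C$, the dimension of the variety of perfect ideals is controlled by the canonical threshold of $X$, and the components that reach the resulting bound are counted by the divisorial valuations computing this threshold (Corollary~\ref{threshold}).

\smallskip

Both theorems start from the fact, proved in Section~\ref{perfect}, that the perfect ideals are those cut out on $X$ by curves of the ambient space. They therefore form the special fiber of a weak N\'eron model for the Hilbert scheme of the nearby fiber of $f$. We exploit this in two ways. The first is topological. It uses A'Campo's vanishing argument for Lefschetz numbers \cite{ac1}, in the spirit of the trace formula of Nicaise and Sebag \cite{ns}. The second, developed in Section~\ref{modifications}, uses Mukai's symplectic form \cite{mukai} and motivic integration \cite{ls} to compare the perfect subschemes of $X$ with those of its total transform by a modification.

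The closest earlier work for the second method is that of Pagano \cite{pagano}. He expresses the motivic integrals of the Hilbert schemes of a Calabi--Yau surface over a discretely valued field through symmetric powers of integrals on the surface, using weak N\'eron models built by semistable reduction and Weil restriction. For the affine plane, a computation of this kind underlies Yasuda's proof of Bhargava's mass formula \cite{yasuda}. Thus the exponential shape of such integrals was known. What we add is that they compute intrinsic moduli spaces of ideals of an arbitrarily singular fiber, in any characteristic. A different relation between Igusa zeta functions and Hilbert schemes, through curvilinear subschemes, is due to Rossinelli \cite{ros}.

\section{Perfect subschemes}\label{perfect}

Since we will need modifications of affine space, we begin in a global setting. Let $Y$ be a smooth irreducible quasi-projective $K$-variety of dimension $d+1$, where $d\in\{1,2\}$. Let $f=f_1\cdots f_r$ be a product of regular functions which defines a dominant, hence flat, morphism $Y\to\A^1=\spec K[u]$. Its fibers, over any field, are Gorenstein of pure dimension $d$. We denote the fiber over $0$ by $X$.

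A finite subscheme $Z$ of a fiber is {\bf perfect} if $\OO_Z$ has finite projective dimension over the local rings of that fiber. This property is not affected by extending the field. The length $\ell(Z)$ is the dimension of $\OO_Z$ over the field in question. Let $\mathcal H^n=\Hilb^n(Y/\A^1)$ be the relative Hilbert scheme, whose fiber over $0$ is $\Hilb^n(X)$, and let $\mathcal P^n\subseteq\mathcal H^n$ be the locus of perfect subschemes.

The first two statements adapt classical arguments (see \cite{schaps} and \cite{zheng}).

\begin{lemma}\label{normal}
Let $A$ be a Gorenstein local ring of dimension two and $I$ an ideal of finite colength and finite projective dimension. Then the length of $\Hom_A(I,A/I)$ is twice that of $A/I$.
\end{lemma}

\begin{proof}
There is a free resolution $0\to A^s\to A^{s+1}\to A$ of $A/I$. Hence the lengths of the modules $\Ext^j_A(A/I,A/I)$, $0\le j\le2$, have alternating sum zero. For $j=0$ and $j=1$ these modules are $A/I$ and $\Hom_A(I,A/I)$. For $j=2$ we get $\Ext^2_A(A/I,A)\otimes A/I=\Ext^2_A(A/I,A)$, which is the Matlis dual of $A/I$ and has the same length.
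\end{proof}

\begin{proposition}\label{smooth}
The locus $\mathcal P^n$ is open in $\mathcal H^n$, and it is smooth over $\A^1$ of relative dimension $dn$.
\end{proposition}

\begin{proof}
Let $B\to A$ be a flat local homomorphism of noetherian local rings, and $A/J$ a quotient which is flat over $B$. A minimal free resolution of $A/J$ restricts to a minimal free resolution on the closed fiber. So the projective dimension of $A/J$ can be computed on that fiber. The locus where a coherent sheaf has finite projective dimension is open, and the universal subscheme is finite over $\mathcal H^n$. It follows that $\mathcal P^n$ is open.

Let $B'\to B$ be a surjection of artinian local $K[u]$-algebras, and consider a $B$-point of $\mathcal P^n$. At a point of its support it is given by an ideal $J$ in a local ring $A$ of $Y\times_{\A^1}\spec B$, and $A/J$ has projective dimension $d$. If $d=1$, its resolution is $0\to A\to A$. If $d=2$, it is $0\to A^s\stackrel{M}{\to}A^{s+1}\to A$. By the Hilbert--Burch theorem \cite[Th.~20.15]{eis}, the last map is then given by the signed maximal minors of $M$ times a common factor. This factor is a unit because $J$ has height two.

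Lift the generator of $J$, respectively the entries of $M$, to the corresponding local ring over $B'$, and form the same complex. It consists of flat $B'$-modules and it is a resolution on the closed fiber, so it resolves a $B'$-flat quotient. This proves smoothness. The relative tangent space at $Z$ is $\Hom(I_Z,\OO_Z)$. It has dimension $n$ if $d=1$, because $I_Z$ is invertible, and $2n$ if $d=2$, by Lemma~\ref{normal}.
\end{proof}

A {\bf section} will be a morphism $\spec K'[[u]]\to\mathcal H^n$ over $\A^1$, with $K'$ a finite extension of $K$. Equivalently, it is a closed subscheme $C$ of $Y\times_{\A^1}\spec K'[[u]]$ which is finite and flat of degree $n$ over $K'[[u]]$. Along $u=0$, this ambient scheme has the same complete local rings as $Y_{K'}$. Thus $C$ is just a finite collection of Cohen--Macaulay formal curve germs on $Y_{K'}$, centered on $X$ and without components in $X$.

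For an effective divisor $D$ of $Y$ supported on $X$, we write $(C,D)=\dim_{K'}\OO_{C\cap D}$. If $g$ is an equation of $D$ near $C$, this number is the order in $u$ of the determinant of $g$ acting on $\OO_C$. In particular it is additive in $D$.

\begin{proposition}\label{sections}
A closed point $Z$ of $\Hilb^n(X)$ is perfect if and only if some section $C$ passes through it. In this case $\ell(Z\cap D)=(C,D)$ for every effective divisor $D\le X$. Moreover, $\ell(Z\cap D)$ is locally constant on the perfect locus of $\Hilb^n(X)$.
\end{proposition}

\begin{proof}
If $Z$ is perfect, Proposition~\ref{smooth} provides a section. Conversely, let $C$ be a section through $Z$. The complete local rings of $Y_{K'}$ are regular, so $\OO_C$ has a finite free resolution over them. The element $f=u$ is a nonzero divisor on these rings and on $\OO_C$. Reducing the resolution modulo $f$ shows that $Z$ is perfect.

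If $D\le X$, then $C\cap D=Z\cap D$. In particular $\ell(Z\cap D)+\ell(Z\cap(X-D))=n$ on the perfect locus. Both summands are upper semicontinuous, so both are locally constant.
\end{proof}

By additivity, for any effective $D$ supported on $X$, the number $(C,D)$ depends only on the connected component $V$ of the perfect locus through which $C$ passes. We denote it by $(V,D)$.

The {\bf value} of a perfect subscheme $Z\subset X$ is the vector $\vv(Z)$ with components $v_i(Z)=\ell(Z\cap\{f_i=0\})$. Their sum $|\vv(Z)|$ is $\ell(Z)$. The perfect subschemes of value $\mm$ form a smooth open subscheme $\Perf^\mm(X)$ of $\Hilb^{|\mm|}(X)$. When $Y=\A^{d+1}$, the variety $H_\mm$ of the introduction is the closed subset of those supported at the origin, and $P_X$ is the {\bf Poincar\'e series} of $X$.

\begin{remark}
Let $X$ be a reduced complex plane curve with branches $f_1,\ldots,f_r$, let $\m$ be the maximal ideal of $\OO$, and let $J(\mm)\subseteq\OO$ be the valuation ideals. The points of $H_\mm$ are the principal ideals $(g)$, where $g$ has value $\mm$ for the valuations of the branches. Fix $N>|\mm|$ and let $G\subset\PP(\OO/\m^N)$ be the set of classes of these elements. The fibers of $G\to H_\mm$ are the affine spaces $(g+\m g)/\m^N$. By inclusion and exclusion,
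$$
\chi(H_\mm)=\chi(G)=\sum_{\underline\epsilon\in\{0,1\}^r}(-1)^{|\underline\epsilon|}\dim J(\mm+\underline\epsilon)/\m^N .
$$
This is the coefficient of $\t^\mm$ in the usual Poincar\'e series of the curve (see \cite{cdg} and \cite[Section~4]{dgn}).
\end{remark}

\begin{remark}
Let $(R,\m)$ be the ambient power series ring, and allow the $f_i$ to be power series. By the two proofs above, an ideal $I\ni f$ of finite colength $n>0$ in $R$ is perfect modulo $f$ if and only if $I=J+(f)$ with $R/J$ Cohen--Macaulay of dimension one. Since $\m^{n+1}\subseteq\m I$, Nakayama's lemma shows that $H_\mm$ depends only on the $f_i$ modulo $\m^{|\mm|+1}$. So nothing is lost by working with polynomials.
\end{remark}

\section{Monodromy and Alexander polynomial}\label{monodromy}

In this section $K=\C$ and $Y=\C^{d+1}$, with $d\in\{1,2\}$. For $\tau\in(\C^*)^r$, consider the rank one local system on $(\C^*)^r$ with monodromy $\tau_i$ along the $i$th factor. Let $L_\tau$ be its pull-back to $Y\setminus X$ by $(f_1,\ldots,f_r)$. Let $F$ be the Milnor fiber of $f$ at the origin and $h$ the monodromy operator on $H^*(F,L_\tau)$. The {\bf monodromy zeta function} of $X$ is the power series $\Delta_X(\t)$ characterized by
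\begin{equation}\label{zeta}
\Delta_X(s\tau_1,\ldots,s\tau_r)=\prod_{q\ge0}\det\big(1-sh\mid H^q(F,L_\tau)\big)^{(-1)^{q+1}}
\end{equation}
for all $\tau$ (see \cite{ac2} for $r=1$ and \cite{sabbah} in general). For a reduced plane curve with $r\ge2$ branches $f_i$, it is the Alexander polynomial of the link \cite{en}.

We will use nearby cycles, for which we refer to \cite{dimca}. Let $W$ be a variety with a function $u$, and $\mathcal F$ a constructible complex on $\{u\ne0\}$. For $w\in\{u=0\}$, the {\bf local Lefschetz number} $\lambda(\mathcal F)(w)$ is the alternating trace of the monodromy on the stalk at $w$ of the nearby cycles of $\mathcal F$. It is a constructible function of $w$. Nearby cycles commute with proper direct images, so for a proper morphism $\sigma$ one has
\begin{equation}\label{push}
\lambda(R\sigma_*\mathcal F)(w)=\int_{\sigma^{-1}(w)}\lambda(\mathcal F)\,d\chi .
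\end{equation}

Fix $n\ge1$. We remove from $\A^1$ the nonzero critical values of $f$ and give $\mathcal H^n$ its reduced structure. By Proposition~\ref{smooth}, it is smooth where $u\ne0$. Let $\mathcal S\subset\Sym^n(Y)$ be the variety of cycles contained in a fiber of $f$, and $\rho:\mathcal H^n\to\mathcal S$ the Hilbert--Chow morphism, which is proper. The norms $\Nm(f_i)(p_1+\cdots+p_n)=\prod_jf_i(p_j)$ are functions on $\mathcal S$ with product $u^n$. They map $\{u\neq0\}$ to $(\C^*)^r$, so $\tau$ determines a rank one local system $\mathcal L$ there. We use the same letter for its pull-backs.

\begin{lemma}\label{trace}
For $Z\in\Hilb^n(X)$, the number $\lambda(\mathcal L)(Z)$ equals $\tau^{\vv(Z)}$ if $Z$ is perfect and $0$ otherwise.
\end{lemma}

\begin{proof}
If $Z$ is perfect, then $\mathcal H^n$ is smooth at $Z$ and $u$ is a coordinate. Each $\Nm(f_i)$ is a unit times a power of $u$, and restriction to a section shows that the exponent is $v_i(Z)$. The Milnor fiber of $u$ at $Z$ is contractible, and the monodromy is multiplication by $\tau^{\vv(Z)}$.

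Assume that $Z$ is not perfect. Choose a proper morphism $\sigma:W\to\mathcal H^n$ which is an isomorphism over $u\ne0$, with $W$ smooth and $\{u=0\}$ a normal crossing divisor. At a point $w\in\sigma^{-1}(Z)$, write $u=y_1^{b_1}\cdots y_p^{b_p}$ in local coordinates. The case $p=b_1=1$ cannot occur, since it would give a section through $Z$, contrary to Proposition~\ref{sections}.

If $p=1$ and $b_1>1$, the monodromy permutes cyclically the $b_1$ components of the Milnor fiber at $w$, so $\lambda(\mathcal L)(w)=0$. If $p>1$, the Milnor fibration is homotopy equivalent to a homomorphism $(S^1)^p\to S^1$, and the monodromy is a translation of its kernel $G$. Then $H^*(G,\mathcal L)=H^0(G,\mathcal L)\otimes\bigwedge^*\C^{p-1}$, with trivial action on the second factor, and again $\lambda(\mathcal L)(w)=0$. Now apply (\ref{push}).
\end{proof}

\begin{theorem}\label{euler}
Write $\t^j=(t_1^j,\ldots,t_r^j)$. Then
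$$
\sum_\mm\chi(H_\mm)\,\t^\mm=
\begin{cases}
\Delta_X(\t)&\text{if $X$ is a curve in $\C^2$},\\[1mm]
\prod_{j\ge1}\Delta_X(\t^j)&\text{if $X$ is a surface in $\C^3$}.
\end{cases}
$$
\end{theorem}

\begin{proof}
Let $o\in\mathcal S$ be the cycle supported at the origin. By (\ref{push}) and Lemma~\ref{trace},
\begin{equation}\label{left}
\lambda(R\rho_*\mathcal L)(o)=\sum_{|\mm|=n}\chi(H_\mm)\,\tau^\mm .
\end{equation}
We now compute the left hand side from the nearby fibers.

For a sequence $a=(a_j)_{j\ge1}$ of nonnegative integers with $\sum ja_j=n$, let $\mathcal S_a\subset\prod_j\Sym^{a_j}(Y)$ be the variety of tuples of cycles $(c_j)$ contained in a common fiber of $f$. Let $\kappa_a:\mathcal S_a\to\mathcal S$ be the finite map $(c_j)\mapsto\sum jc_j$. If $d=2$, then over $u\ne0$ we have the decomposition of G\"ottsche and Soergel \cite{gs},
\begin{equation}\label{decomp}
R\rho_*\C\cong\bigoplus_a\kappa_{a*}\C\,\big[\,2\textstyle\sum_ja_j-2n\,\big].
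\end{equation}
Their proof applies to a smooth family of surfaces. Indeed, $\rho$ is semismall with smooth source and irreducible fibers, and all the strata, which are indexed by the sequences $a$, are relevant. The space $\mathcal S_a$ has quotient singularities and $\kappa_a$ is birational onto the closure of the corresponding stratum. So (\ref{decomp}) is the decomposition theorem for $\rho$. If $d=1$, then $\rho$ is a homeomorphism over $u\neq0$, and (\ref{decomp}) holds with the single term $a=(n,0,0,\ldots)$.

There is one point of $\mathcal S_a$ over $o$. It has a basis of neighborhoods defined by requiring that $u$ be small and that the cycles lie in a Milnor ball of $f$. Over the punctured disc, these neighborhoods are fibrations with fiber $\prod_j\Sym^{a_j}(F)$. The pull-back of $\mathcal L$ to $\prod_jF^{a_j}$ is the external product of $a_j$ copies of $L_{\tau^j}$ for each $j$. Therefore the stalk of the nearby cycles at that point is
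$$
\bigotimes_j\Sym^{a_j}H^*(F,L_{\tau^j}),
$$
with symmetric powers in the graded sense and the monodromy induced by $h$.

For an endomorphism $h$ of a graded vector space, the alternating traces on the symmetric powers have generating series $\prod_q\det(1-sh\mid H^q)^{(-1)^{q+1}}$. Tensor (\ref{decomp}) with $\mathcal L$, and note that all the shifts are even. Multiplying (\ref{left}) by $s^n$, adding over $n$ and using (\ref{zeta}), we obtain
$$
\sum_\mm\chi(H_\mm)\,s^{|\mm|}\tau^\mm=\prod_j\Delta_X(s^j\tau_1^j,\ldots,s^j\tau_r^j).
$$
Here $j=1$ if $d=1$, and $j$ runs over all positive integers if $d=2$. Since $\tau$ is arbitrary, the theorem follows.
\end{proof}

By M\"obius inversion, the numbers $\chi(H_\mm)$ of a surface determine $\Delta_X$. For an isolated singularity they therefore determine the Milnor number and the characteristic polynomial of the monodromy.

\begin{remark}
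The theorem has no analogue of the same form for $d=3$. For a smooth threefold, the series $\sum\chi(H_n)t^n$ is MacMahon's function
$$
M(t)=\prod_{j\ge1}(1-t^j)^{-j}=1+t+3t^2+6t^3+13t^4+\cdots,
$$
so the only candidate is $\prod_j\Delta_X(t^j)^j$. For $X=\{y^2=x^3\}\subset\C^4$, this product is $M(t^2)M(t^3)/M(t^6)$. Its coefficient of $t^{11}$ is $13+6-1=18$.

On the other hand, a three-dimensional torus acts on $\OO=A[[z,w]]$, where $A=\C[[\xi^2,\xi^3]]$. The fixed ideals are spanned by subspaces $I_{ij}z^iw^j$, with $I_{ij}$ a monomial ideal of $A$. An $\OO$-module of finite length has finite projective dimension over $\OO$ if and only if it has finite projective dimension over $A$. So a fixed ideal is perfect exactly when every $I_{ij}$ is principal, say $I_{ij}=(\xi^{p_{ij}})$. Thus $\chi(H_n)$ is the number of plane partitions $(p_{ij})$ of $n$ in which no two adjacent entries, zeros included, differ by exactly $1$. For $n=11$ there are $1$, $6$, $8$ and $5$ of them with one, two, three and four nonzero entries, and no others. Hence $\chi(H_{11})=20$.
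\end{remark}

\section{Modifications}\label{modifications}

From now on $d=2$, and $K$ is again any perfect field. Let $\mathcal M_K$ be the Grothendieck ring of $K$-varieties localized at $\LL$. In positive characteristic we also identify, as is customary, varieties related by a universal homeomorphism \cite{cns}. This does not affect the number of points over a finite field.

We need the following theorem of Loeser and Sebag. Let $\mathcal U$ and $\w{\mathcal U}$ be smooth separated $K[[u]]$-schemes of finite type with the same generic fiber $U$, of pure dimension. Let $\omega$ be a nowhere vanishing form of top degree on $U$. Assume that, for each finite extension $K'$ of $K$, the subsets $\mathcal U(K'[[u]])$ and $\w{\mathcal U}(K'[[u]])$ of $U(K'((u)))$ coincide. Then the element
\begin{equation}\label{volume}
\sum_V[V]\,\LL^{-\ord_V\omega}\in\mathcal M_K,
\end{equation}
where $V$ runs over the connected components of the special fiber, is the same for both schemes. This is \cite[Th.-Def.~4.1.2 and Prop.~4.3.1]{ls}, since the two formal completions are weak N\'eron models of the union of their rigid generic fibers. The order $\ord_V\omega$ can be computed along any section through $V$.

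The form we use is the Pfaffian of Mukai's pairing \cite{mukai}. That pairing remains nondegenerate on singular and nonreduced fibers, as long as the subscheme is perfect.

\begin{lemma}\label{form}
Each regular $3$-form $\theta$ on $Y$ determines a relative $2n$-form $\omega_\theta$ on $\mathcal P^n\to\A^1$, compatibly with restriction to open subsets of $Y$, with the following properties.
\begin{enumerate}
\item The form $\omega_\theta$ does not vanish at the subschemes which avoid the zeros of $\theta$.
\item If the divisor $D$ of $\theta$ is supported on $X$, the order of $\omega_\theta$ along a section $C$ is $(C,D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\spec B$ be an affine open subset of $\mathcal P^n$, and let $\mathcal Z\subset Y_B=Y\times_{\A^1}\spec B$ be the universal subscheme. The morphism $Y_B\to\spec B$ is flat and Gorenstein of relative dimension two. By means of $du$, we identify its dualizing sheaf with the pull-back $\Omega$ of $\Omega^3_Y$. The sheaf $\OO_{\mathcal Z}$ has finite projective dimension and is finite over $B$. By Grothendieck duality, composition and trace give a perfect pairing of complexes
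$$
R\Hom(\OO_{\mathcal Z},\OO_{\mathcal Z}\otimes\Omega)\otimes^L_BR\Hom(\OO_{\mathcal Z},\OO_{\mathcal Z})\longrightarrow B[-2].
$$
As in Lemma~\ref{normal}, the cohomology modules of the second complex are $\OO_{\mathcal Z}$, the relative tangent module $T=\Hom(I_{\mathcal Z},\OO_{\mathcal Z})$, and the $B$-dual of $\OO_{\mathcal Z}\otimes\Omega$. All three are projective over $B$, so the induced pairing in degree one is perfect. For $a,b\in T=\Ext^1(\OO_{\mathcal Z},\OO_{\mathcal Z})$, put
$$
\sigma_\theta(a,b)=\operatorname{Tr}(\theta\cdot a\circ b).
$$
This form is nondegenerate where $\theta$ generates $\Omega$ along $\mathcal Z$, and it depends only on a neighborhood of $\mathcal Z$.

It is also alternating. Indeed, $a$ is a deformation of $\mathcal Z$ over $B[\varepsilon]/(\varepsilon^2)$, and it extends over $B[\varepsilon]/(\varepsilon^3)$ by Proposition~\ref{smooth}. Let $\partial+\varepsilon\partial_1+\varepsilon^2\partial_2$ be the differential of a local free resolution of this extension. Then $\partial_1$ represents $\pm a$, and $\partial_1^2=-\partial\partial_2-\partial_2\partial$ is homotopic to zero. So $a\circ a=0$. We define $\omega_\theta$ as the Pfaffian of $\sigma_\theta$, and property 1 follows.

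For property 2, write $\theta=g\theta_0$ on an open subset of $Y$ containing the closed points of $C$, with $\theta_0$ nowhere zero. Then $\sigma_\theta(a,b)=\sigma_{\theta_0}(ga,b)$. Hence twice the order of $\omega_\theta$ along $C$ is the order of the determinant of $g$ on $\Hom(I_C,\OO_C)$. We compute this determinant over $K'((u))$. By Lemma~\ref{normal}, at each point of the artinian ring $\OO_C[1/u]$, the module $\Hom(I_C,\OO_C)[1/u]$ has twice the length of the ring. So the determinant is the square of that of $g$ on $\OO_C$, and its order is $2(C,D)$.
\end{proof}

By a {\bf modification} we mean a projective birational morphism $\pi:\w Y\to Y$, with $\w Y$ smooth, which is an isomorphism over $Y\setminus X$. We denote its relative canonical divisor by $K_\pi$. The functions $f_i\circ\pi$ define the total transform $\w X$ of $X$, with its nonreduced structure, and the values of its perfect subschemes.

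\begin{theorem}\label{change}
Assume that $Y$ has a nowhere vanishing $3$-form, and let $\pi$ be a modification. For every $\mm\in\ZZ^r_{\ge0}$,
$$
[\Perf^\mm(X)]=\sum_V[V]\,\LL^{-(V,K_\pi)}\quad\text{in }\mathcal M_K,
$$
where $V$ runs over the connected components of $\Perf^\mm(\w X)$.
\end{theorem}

\begin{proof}
Set $n=|\mm|$. Let $\mathcal U$ be obtained from $\mathcal P^n\times_{\A^1}\spec K[[u]]$ by deleting the components of the special fiber whose value is not $\mm$. Define $\w{\mathcal U}$ in the same way from $\w Y$. Both schemes are smooth of relative dimension $2n$, and $\pi$ identifies their generic fibers.

A $K'((u))$-point of this generic fiber is a finite subscheme over $K'((u))$. It extends to a section if and only if its schematic closure is proper, and therefore finite, over $K'[[u]]$. Since $\pi$ is proper, this happens in $Y$ if and only if it happens in $\w Y$. In that case both sections lie in the perfect locus, by Proposition~\ref{sections}. They have the same value, because $v_i$ is the order of the determinant of $f_i$, which can be computed over $K'((u))$. Hence $\mathcal U(K'[[u]])=\w{\mathcal U}(K'[[u]])$.

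Let $\theta$ be the given $3$-form. The forms $\omega_\theta$ and $\omega_{\pi^*\theta}$ agree on the generic fiber and do not vanish there. By Lemma~\ref{form}, their order is $0$ along the special fiber of $\mathcal U$, and it is $(V,K_\pi)$ along a component $V$ of the special fiber of $\w{\mathcal U}$. The statement is now the invariance of (\ref{volume}).
\end{proof}

To use this theorem, we need to know the perfect subschemes of a multiple smooth surface. Let $E\subset Y$ be a smooth divisor and $N\ge1$. Any finite set of points has a neighborhood on which $E$ has an equation $z$, and there Section~\ref{perfect} applies to the function $z^N$. In particular, a perfect subscheme $Z$ of $NE$ has length $Ne$, where $e=\ell(Z\cap E)$.

\begin{lemma}\label{multiple}
The variety of perfect subschemes of $NE$ of length $Ne$ has class $\LL^{2(N-1)e}\,[\Hilb^e(E)]$.
\end{lemma}

\begin{proof}
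This variety is reduced and $\ell(Z\cap E)$ is constant on it, so $Z\mapsto Z\cap E$ is a morphism to $\Hilb^e(E)$. We show that it is Zariski locally trivial with fiber $\A^{2(N-1)e}$. We may assume that $E$ has a global equation $z$. Let $\mathcal G$ be the relative Hilbert scheme of $e$ points for $z:Y\to\A^1$. As $E$ is smooth, $\mathcal G\to\A^1$ is smooth of relative dimension $2e$ along its fiber $\Hilb^e(E)$.

By Proposition~\ref{sections}, a perfect subscheme $Z\subset NE$ is cut out by $z^N$ on a curve $C$. Since $\OO_C$ is free over $K'[[z]]$, the ring $\OO_Z$ is free over $K'[z]/(z^N)$. Conversely, a subscheme with this last property extends over $K'[[z]]$ by the smoothness of $\mathcal G$, and so it is perfect. By the fiberwise criterion of flatness, our variety is therefore the scheme of sections of $\mathcal G$ modulo $z^N$. This is a tower of $N-1$ affine bundles of rank $2e$ over $\Hilb^e(E)$.
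\end{proof}

\section{Poincar\'e series}\label{series}

We return to a surface $X\subset\A^3$ through the origin. An {\bf embedded resolution} will be a modification $\pi:\w Y\to\A^3$ such that $\w X=\sum_\alpha N_\alpha E_\alpha$ has simple normal crossings and $\pi^{-1}(0)$ is a union of components $E_\alpha$, $\alpha\in\Gamma$. One exists in every characteristic: blow up the origin and apply \cite{cjs}.

Let $\nu_\alpha$ be the divisorial valuation defined by $E_\alpha$, and $k_\alpha$ the coefficient of $E_\alpha$ in $K_\pi$. We set
$$
\nuv^\alpha=(\nu_\alpha(f_1),\ldots,\nu_\alpha(f_r)),\qquad T_\alpha=\LL^{2N_\alpha-k_\alpha-1}\,\t^{\nuv^\alpha},
$$
so that $|\nuv^\alpha|=N_\alpha$. For a set $J$ of indices, $E_J^\circ$ denotes the set of points which lie on $E_\alpha$ exactly for $\alpha\in J$, and $E^\circ_\alpha=E^\circ_{\{\alpha\}}$. Define the rational series
$$
\Phi_\pi(\t)=\LL^{-1}\sum_{J\cap\Gamma\ne\emptyset}(\LL-1)^{\#J-1}\,[E_J^\circ]\prod_{\alpha\in J}\frac{T_\alpha}{1-T_\alpha}.
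$$

Let $W_\mm$ be the variety of jets $\gamma$ of order $|\mm|$ on $\A^3$, centered at the origin, with $\ord f_i(\gamma)=m_i$ for all $i$. The {\bf motivic Igusa zeta function} is
$$
Z_f(\t)=\sum_\mm[W_\mm]\,\LL^{-3(|\mm|+1)}\,\t^\mm .
$$
The change of variables formula for arcs \cite{dl,cns} gives
\begin{equation}\label{denef}
Z_f(\t)=\LL^{-3}\sum_{J\cap\Gamma\neq\emptyset}(\LL-1)^{\#J}[E_J^\circ]\prod_{\alpha\in J}\frac{\LL^{-k_\alpha-1}\t^{\nuv^\alpha}}{1-\LL^{-k_\alpha-1}\t^{\nuv^\alpha}} .
\end{equation}

The {\bf plethystic exponential} is defined on series over $\mathcal M_K$ without constant term. It turns sums into products, and for a quasi-projective variety $V$ and $a\in\ZZ$ it satisfies
$$
\Exp([V]\LL^a\t^\mm)=\sum_{j\ge0}[\Sym^j(V)]\,\LL^{ja}\,\t^{j\mm}.
$$
In this notation, G\"ottsche's formula for a smooth quasi-projective surface $S$ reads
\begin{equation}\label{goettsche}
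\sum_{e\ge0}[\Hilb^e(S)]\,s^e=\Exp\Big([S]\,\frac{s}{1-\LL s}\Big)
\end{equation}
(see \cite{go}, and \cite[Th.~5.1]{ll} for an arbitrary field).

Following \cite{bfln}, we say that $\pi$ is {\bf $n$-separating} if $N_\alpha+N_\beta>n$ whenever two distinct components $E_\alpha$ and $E_\beta$ meet.

\begin{lemma}\label{separate}
For every embedded resolution $\pi$ and every $n$, there is an $n$-separating embedded resolution $\pi'$ with $\Phi_{\pi'}=\Phi_\pi$.
\end{lemma}

\begin{proof}
Blow up an irreducible component of an intersection $E_\alpha\cap E_\beta$ for which $N_\alpha+N_\beta$ is minimal. The new divisor $E_\gamma$ has $\nuv^\gamma=\nuv^\alpha+\nuv^\beta$ and $k_\gamma=k_\alpha+k_\beta+1$, so $T_\gamma=T_\alpha T_\beta$. The new double curves lie on $E_\gamma$ and have a larger sum of multiplicities. Thus finitely many such steps give an $n$-separating resolution.

Over the center, $E_\gamma$ consists of two sections, which lie on the strict transforms of $E_\alpha$ and $E_\beta$, and of a $\mathbb G_m$-bundle. So the invariance of $\Phi$ under one step follows from the identity
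$$
\frac{T_\alpha}{1-T_\alpha}\cdot\frac{T_\beta}{1-T_\beta}=\frac{T_\gamma}{1-T_\gamma}\Big(1+\frac{T_\alpha}{1-T_\alpha}+\frac{T_\beta}{1-T_\beta}\Big),
$$
applied on each stratum of the center.
\end{proof}

\begin{theorem}\label{main}
Let $X=\{f_1\cdots f_r=0\}\subset\A^3$ be a surface over a perfect field, and let $\pi$ be an embedded resolution of $X$. Then, in $\mathcal M_K[[t_1,\ldots,t_r]]$,
$$
P_X(\t)=\Exp\big(\Phi_\pi(\t)\big)\qquad\text{and}\qquad(\LL-1)\,\Phi_\pi(\t)=\LL^2\,Z_f(\LL^2t_1,\ldots,\LL^2t_r).
$$
\end{theorem}

\begin{proof}
The second equality is immediate from (\ref{denef}). We prove the first one modulo terms of total degree greater than $n$, for each $n$, and write $\equiv$ for this congruence. By Lemma~\ref{separate}, we may assume that $\pi$ is $n$-separating. Then
\begin{equation}\label{phi}
\Phi_\pi\equiv\LL^{-1}\sum_{\alpha\in\Gamma}[E_\alpha^\circ]\,\frac{T_\alpha}{1-T_\alpha}.
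\end{equation}

Let $Z\subset\w X$ be a perfect subscheme of length at most $n$, and set $e_\alpha=\ell(Z\cap E_\alpha)$. For a section $C$ through $Z$, Proposition~\ref{sections} and additivity give
$$
\ell(Z)=\sum_\alpha e_\alpha N_\alpha,\qquad\vv(Z)=\sum_\alpha e_\alpha\nuv^\alpha,\qquad(C,K_\pi)=\sum_\alpha e_\alpha k_\alpha .
$$
The first equality shows that no point of $Z$ lies on two components. So $Z$ is a disjoint union of perfect subschemes of the multiple surfaces $N_\alpha E_\alpha^\circ$, and these can be chosen independently. By Theorem~\ref{change} and Lemma~\ref{multiple},
$$
\sum_\mm[\Perf^\mm(X)]\,\t^\mm\equiv\prod_\alpha\ \sum_{e\ge0}[\Hilb^e(E_\alpha^\circ)]\,\big(\LL^{2(N_\alpha-1)-k_\alpha}\,\t^{\nuv^\alpha}\big)^e .
$$

The same argument applies to $\A^3\setminus\{0\}$. It expresses the series of $X\setminus\{0\}$ as the product of the factors with $\alpha\notin\Gamma$. A perfect subscheme of $X$ splits uniquely into a perfect part supported at the origin and a perfect part which avoids it. So the quotient of the two series is $P_X$, that is,
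\begin{equation}\label{product}
P_X(\t)\equiv\prod_{\alpha\in\Gamma}\ \sum_{e\ge0}[\Hilb^e(E_\alpha^\circ)]\,(\LL^{-1}T_\alpha)^e .
\end{equation}
By (\ref{goettsche}), the right hand side is the exponential of the right hand side of (\ref{phi}).
\end{proof}

In particular $\Phi_\pi$ does not depend on $\pi$, and $P_X$ determines $Z_f$.

\begin{remark}
In the formulas of A'Campo type for plane curves and plane divisorial valuations, each factor counts the symmetric powers of an exceptional curve. Formula (\ref{product}) has the same shape, with the Hilbert schemes of the exceptional surfaces in their place. For $K=\C$, taking Euler characteristics gives
$$
\sum_\mm\chi(H_\mm)\,\t^\mm=\prod_{\alpha\in\Gamma}\prod_{j\ge1}\big(1-\t^{j\nuv^\alpha}\big)^{-\chi(E_\alpha^\circ)}.
$$
Since $\Delta_X=\prod_{\alpha\in\Gamma}(1-\t^{\nuv^\alpha})^{-\chi(E_\alpha^\circ)}$ by \cite{ac2,sabbah}, this is a second proof of Theorem~\ref{euler} for surfaces. For $r=1$, the series multiplied by $t^{-\chi(F)/24}$ is the eta product $\prod_{\alpha\in\Gamma}\eta(t^{N_\alpha})^{-\chi(E_\alpha^\circ)}$, where $\eta(t)=t^{1/24}\prod_{j\ge1}(1-t^j)$. So it is modular for every surface singularity in $\C^3$.
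\end{remark}

Now let $K=\F_q$. Denote by $Z_{f,j}$ the local Igusa zeta function over $\F_{q^j}((u))$,
$$
Z_{f,j}(\t)=\int_{(u\F_{q^j}[[u]])^3}t_1^{\ord f_1(x)}\cdots t_r^{\ord f_r(x)}\,dx,
$$
where the Haar measure gives volume one to $\F_{q^j}[[u]]^3$.

\begin{corollary}\label{finite}
Let $f_1,\ldots,f_r$ be nonzero elements of the maximal ideal of $\F_q[[x,y,z]]$, and let $I$ run over the perfect ideals of $\F_q[[x,y,z]]/(f_1\cdots f_r)$. Then
$$
\sum_I\t^{\vv(I)}=\exp\Big(\sum_{j\ge1}\frac{q^{2j}}{j\,(q^j-1)}\,Z_{f,j}(q^{2j}t_1^j,\ldots,q^{2j}t_r^j)\Big).
$$
\end{corollary}

\begin{proof}
By the last remark of Section~\ref{perfect}, each coefficient on the left depends only on finite jets of the $f_i$, and the same is clear on the right. So we may assume that the $f_i$ are polynomials. Counting rational points sends $\Exp([V]\LL^a\t^\mm)$ to $\exp\big(\sum_j\#V(\F_{q^j})\,q^{ja}\t^{j\mm}/j\big)$. Counting points over $\F_{q^j}$ sends $Z_f$ to $Z_{f,j}$. It remains to apply Theorem~\ref{main}.
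\end{proof}

Finally, take $K=\C$ and $r=1$. For a divisorial valuation $\nu$ centered at the origin of $\C^3$, with value group $\ZZ$, let $k_\nu$ be the coefficient of its divisor in the relative canonical divisor. The {\bf canonical threshold} of $X$ at the origin is $c=\inf_\nu k_\nu/\nu(f)$. Let $\mathcal V$ be the set, possibly empty, of valuations at which the infimum is attained.

\begin{corollary}\label{threshold}
We have $\sup_{n\ge1}\frac1n\dim H_n=2-c$. The number of irreducible components of $H_n$ of dimension $(2-c)n$ is the coefficient of $t^n$ in
$$
\prod_{\nu\in\mathcal V}\big(1-t^{\nu(f)}\big)^{-1}.
$$
\end{corollary}

\begin{proof}
Let $\pi$ be $n$-separating. Formula (\ref{product}) writes $[H_n]$ as a sum indexed by the families $(e_\alpha)_{\alpha\in\Gamma}$ with $\sum e_\alpha N_\alpha=n$. Each $\Hilb^e(E_\alpha^\circ)$ is irreducible of dimension $2e$. So each summand is a power of $\LL$ times the class of an irreducible variety, with total dimension $2n-\sum e_\alpha k_\alpha$. This is at most $(2-c)n$, with equality exactly when $\nu_\alpha\in\mathcal V$ for all $\alpha$ with $e_\alpha\ne0$. The leading term of the Hodge--Deligne polynomial of a variety gives its dimension and the number of components of that dimension. We obtain the upper bound for $\dim H_n$, and the stated count with $\mathcal V$ replaced by $\mathcal V\cap\{\nu_\alpha\mid\alpha\in\Gamma\}$.

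Let $\nu$ be centered at the origin with $\nu(f)\le n$. Its center on $\w Y$ is contained in exactly one component $E_\alpha$, and $\alpha\in\Gamma$. If $e$ is the value of $\nu$ on a local equation of $E_\alpha$, then $\nu(f)=eN_\alpha$ and $k_\nu\ge ek_\alpha$. Since $\w Y$ is smooth, the inequality is strict unless $\nu=\nu_\alpha$. Hence every $\nu\in\mathcal V$ with $\nu(f)\le n$ is one of the $\nu_\alpha$, which completes the count. Moreover, for any $\nu$ and $n=\nu(f)$, the summand with $e_\alpha=e$ shows that $\dim H_n\ge2n-k_\nu$. This gives the supremum.
\end{proof}

\medskip

\noindent{\bf Example.} Let $X\subset\C^3$ be the cone over a smooth plane curve $Q$ of degree $\delta\ge2$. Blowing up the origin gives an embedded resolution. The exceptional plane has $T_\alpha=\LL^{2\delta-3}t^\delta$, the strict transform has $T_\alpha=\LL t$, and they meet along $Q$. Therefore
$$
P_X(t)=\Exp\left(\frac{\LL^{2\delta-4}\,t^\delta}{1-\LL^{2\delta-3}t^\delta}\Big([\PP^2\setminus Q]+(\LL-1)[Q]\,\frac{\LL t}{1-\LL t}\Big)\right),
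$$
and $\sum_n\chi(H_n)t^n=\prod_{j\ge1}(1-t^{\delta j})^{-(\delta^2-3\delta+3)}$. For the quadratic cone,
$$
P_X(t)=1+\LL^2t^2+(\LL^3-\LL)\,t^3+(2\LL^4+\LL^3-\LL^2)\,t^4+\cdots.
$$

The first terms can be checked with Proposition~\ref{sections}. The ideals in $H_2$ are cut out by the lines through the origin which do not lie on $X$, so $H_2=\PP^2\setminus Q$. Those in $H_3$ are cut out by smooth curves with contact three. The tangent direction of such a curve lies on $Q$, and its second order term lies in the complement of a line in a plane, which gives $(\LL+1)(\LL^2-\LL)$.

For this cone $c=1$, and $\mathcal V$ has one valuation for each value $\nu(f)=2,3,4,\ldots$. They come from the exceptional plane and from blowing up repeatedly the intersection of the last divisor with the strict transform of $X$. By Corollary~\ref{threshold}, the number of $n$-dimensional components of $H_n$ is the number of partitions of $n$ into parts greater than one.

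\end{document}
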